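\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\def\CC{\mathbb{C}}
\def\Gm{\mathbb{G}_m}
\def\QQ{\mathbb{Q}}
\def\Qp{\mathbb{Q}_p}
\def\Ql{\mathbb{Q}_\ell}
\def\UU{\mathbb{U}}
\def\ZZ{\mathbb{Z}}
\def\Zp{\mathbb{Z}_p}
\def\Zl{\mathbb{Z}_\ell}
\def\calC{\mathcal{C}}
\def\calD{\mathcal{D}}
\def\calH{\mathcal{H}}
\def\calN{\mathcal{N}}
\def\calO{\mathcal{O}}
\def\calS{\mathcal{S}}
\def\calU{\mathcal{U}}
\def\gotho{\mathfrak{o}}
\def\Kbar{\overline{K}}
\def\Sbar{\overline{S}}
\def\an{\mathrm{an}}
\def\loc{\mathrm{loc}}
\def\dR{\mathrm{dR}}
\def\crys{\mathrm{crys}}
\def\tr{\mathrm{tr}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
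\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}

\title{Analytic Brauer classes and zero-cycles on $p$-adic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Brauer group of a surface over a $p$-adic field need not detect all
zero-cycles modulo divisible ones. We show that the group $H^2(\Gm)$ of the
associated Berkovich space does, $p$-primary part included, for surfaces of
geometric genus zero and for surfaces dominated by a product of curves, with
no hypothesis on the reduction. For an arbitrary surface, we bound the
failure in terms of the defect in Tate's conjecture for the special fibre of
a semistable alteration.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth projective variety over a finite extension $K$ of $\Qp$.
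Evaluation of Brauer classes at closed points defines a pairing
\[
\CH_0(X) \times \Br(X) \to \QQ/\ZZ.
\]
For $X$ a curve, Lichtenbaum \cite{lichtenbaum} proved that every character
of finite order of $\CH_0(X)$ comes from a Brauer class. This fails for
surfaces. Parimala and Suresh \cite{parimala-suresh} found a conic bundle
over a curve carrying a zero-cycle which is not divisible, but is orthogonal
to the Brauer group. Esnault and Wittenberg \cite{esnault-wittenberg} later
found a simply connected surface whose cycle class map modulo $2$ is not
injective.

This leaves the problem of finding a replacement for the Brauer group which
detects all zero-cycles on a surface. There are positive results for the
Brauer group itself when the geometric genus $p_g$ vanishes and the reduction
of the Albanese variety is restricted; see for instance \cite{saito}. The
extensions of Lichtenbaum's theorem by van Hamel \cite{vanhamel} and Kai
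\cite{kai} concern the Picard and Albanese varieties, rather than the kernel
of the Albanese map. Saito and Sato describe the prime-to-$p$ quotients of
$\CH_0$ through the cohomology of a regular model \cite{saito-sato}, and they
study the kernel of the pairing on the Brauer side
\cite{saito-sato-brauer}.

We propose to use the group $\Br^{\an}(S) = H^2(S^{\an}, \Gm)$, computed in the
\'etale topology of the Berkovich space of the surface $S$. It contains classes
of infinite order which are trivial locally on $S^{\an}$. These vanish on all
zero-cycles, but their roots need not, and the roots supply the missing
characters. The main result (Theorem~\ref{T:main}) is that \emph{every
character of finite order of $\CH_0(S)$ comes from $\Br^{\an}(S)$}, provided that
either $p_g(S) = 0$, or $S$ is dominated by a surface with a semistable model
whose special fibre has components satisfying Tate's conjecture. The result
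is thus unconditional for all conic bundles, including that of Parimala and
Suresh, and for all products of curves, abelian surfaces and Kummer surfaces.
We have not removed Tate's conjecture in general. For an arbitrary surface,
what we prove is that the undetected characters of $\ell$-power order form a
finite group, with number of generators bounded by the defect in that
conjecture.

The proof begins with Bloch's method for torsion cycles of codimension two,
as in \cite{ctss}. Together with the Kummer sequence on $S^{\an}$, it reduces
the problem to a statement with $\Ql$-coefficients, which can be checked after
an alteration. That statement describes the classes in $H^3(S, \Ql(1))$
orthogonal to all classes of coniveau one. For $\ell \neq p$, the argument is
close to those of \cite{asakura-saito, saito-sato}. For $\ell = p$, the main
point is that the dual exponential of such a class vanishes
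(Theorem~\ref{T:dual exp}); this step is unconditional. By relative $p$-adic
Hodge theory, the integral of a de Rham class over a small rectangle of
algebraic curves is a Frobenius-invariant period. We use this to produce a
local primitive of the dual exponential which is algebraic along many curves,
and hence algebraic.

\section{Analytic Brauer classes}

\begin{defn}
Throughout, $K$ is a finite extension of $\Qp$ with ring of integers
$\gotho_K$ and absolute Galois group $G_K$, and $\Tr$ is the trace from $K$ to
$\Qp$. The letter $\ell$ denotes any prime, possibly $p$. Let $S$ be a smooth
projective geometrically connected surface over $K$, and put
$\Sbar = S \times_K \Kbar$. The self-dual representation
\[
V_\ell = H^2(\Sbar, \Ql(1))
\]
is the orthogonal sum of $\NS(\Sbar) \otimes \Ql$ and a \emph{transcendental
part} $V_\ell^{\tr}$, which vanishes if $p_g(S) = 0$.

By Poincar\'e duality and local Tate duality, for $Z \subseteq S$ closed, the
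finite groups $H^i(Z, \mu_n)$ and $H^{6-i}_Z(S, \mu_n^{\otimes 2})$ are dual. We
write $\langle \cdot, \cdot \rangle$ for this pairing and its limits.
\end{defn}

\begin{defn}
For $X$ a projective $K$-scheme, let $X^{\an}$ be its Berkovich
analytification, with underlying topological space $|X^{\an}|$. Put
\[
\Br^{\an}(X) = H^2_{\mathrm{et}}(X^{\an}, \Gm),
\]
and let $\Br^{\loc}(X)$ be the image of $H^2(|X^{\an}|, \calO^\times)$ in this group.
\end{defn}

We use the following facts from \cite{berkovich-etale}. The space $|X^{\an}|$
is compact, of cohomological dimension at most $\dim X$. We have
$H^i(X^{\an}, \mu_n) = H^i(X, \mu_n)$ for all $n$. For $\nu$ the projection from
the \'etale site to $|X^{\an}|$, the stalks of $R^q \nu_* \Gm$ are Galois
cohomology groups; they vanish for $q=1$ and are torsion for $q=2$.

\begin{lemma} \label{L:torsion}
The group $\Br^{\an}(X)/\Br^{\loc}(X)$ is torsion. If $\dim X \leq 1$, then
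$\Br^{\loc}(X) = 0$, and each element of $\Br^{\an}(X)$ comes from
$H^2(X, \mu_m)$ for some $m$.
\end{lemma}
\begin{proof}
By the Leray spectral sequence, the quotient embeds into the global sections
of the torsion sheaf $R^2 \nu_* \Gm$ on a compact space. The remaining claims
follow from the bound on cohomological dimension and the Kummer sequence.
\end{proof}

\begin{defn} \label{D:pairing}
For $\beta \in \Br^{\an}(S)$ and $x$ a closed point of $S$, let
$\beta(x) \in \QQ/\ZZ$ be the invariant of the restriction of $\beta$ to
$\Br(K(x))$. By Lemma~\ref{L:torsion}, the pullback of $\beta$ to any smooth
projective curve is algebraic. Hence $\beta$ kills principal divisors on curves,
and defines a character of $\CH_0(S)$. This character vanishes for
$\beta \in \Br^{\loc}(S)$, so it always has finite order. We call such characters
\emph{analytic}.

The Kummer sequence gives maps $\kappa_n: \Br^{\an}(S) \to H^3(S, \mu_n)$ with
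kernel $n \Br^{\an}(S)$. For fixed $\ell$, they combine into a map
$\kappa: \Br^{\an}(S) \to H^3(S, \Zl(1))$. Let $\Lambda_\ell$ be the $\Zl$-span of
$\kappa(\Br^{\loc}(S))$. Note that an element of $H^3(S, \Zl(1))$ killed by
$\ell^m$ is the Bockstein of a class in $H^2(S, \mu_{\ell^m})$, and so equals
$\kappa(\beta)$ for an algebraic Brauer class $\beta$ killed by $\ell^m$.
\end{defn}

\section{Torsion zero-cycles}

\begin{defn}
Let $N(n)$ be the homology in the middle of the complex
\begin{equation} \label{eq:gersten}
K_2(K(S))/n \to \bigoplus_C K(C)^\times/n \to Z_0(S)/n,
\end{equation}
where $C$ runs over the integral curves in $S$. If $\alpha \in N(n)$ is
represented by $(f_C)$, then $\sum_C \divi(f_C) = nz$ for a zero-cycle $z$. The
class $z(\alpha)$ of $z$ depends only on $\alpha$, and we obtain a surjection
$z: N(n) \to \CH_0(S)[n]$.
\end{defn}

\begin{theorem} \label{T:MS}
The Gysin maps identify $N(n)$ with the subgroup of
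$H^3(S, \mu_n^{\otimes 2})$ consisting of classes which vanish at the generic
point. In particular, $\CH_0(S)[n]$ is finite.
\end{theorem}
\begin{proof}
This follows from the theorems of Bloch and Ogus \cite{bloch-ogus} and of
Merkurjev and Suslin \cite{merkurjev-suslin}; see \cite[\S 1]{ctss}.
\end{proof}

\begin{lemma} \label{L:compatible}
For $\beta \in \Br^{\an}(S)$ and $\alpha \in N(n)$, we have
$\langle \kappa_n(\beta), \alpha \rangle = \beta(z(\alpha))$ up to a universal sign.
\end{lemma}
\begin{proof}
Represent $\alpha$ by $(f_C)$, with $\sum_C \divi(f_C) = nz$. Let $Z$ be the
union of the curves involved. By purity, $(f_C)$ defines a class
$\alpha_Z \in H^3_Z(S, \mu_n^{\otimes 2})$. By Lemma~\ref{L:torsion}, $\beta|_Z$
comes from some $b \in H^2(Z, \mu_m)$. Then $\kappa_n(\beta)|_Z$ is the Bockstein
of $b$ for $0 \to \mu_n \to \mu_{mn} \to \mu_m \to 0$. Hence
$\langle \kappa_n(\beta), \alpha \rangle$ is, up to sign, the pairing of $b$ with
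the Bockstein of $\alpha_Z$ in $H^4_Z(S, \mu_m^{\otimes 2})$.

Away from a finite set $\Sigma$ of points, $(f_C)$ also defines a class modulo
$mn$ lifting $\alpha_Z$, with boundary $nz$ along $\Sigma$. Since
$H^3_\Sigma(S, \mu_n^{\otimes 2}) = 0$, it follows that the Bockstein of
$\alpha_Z$ is the cycle class of $z$, up to sign. The pairing of this class with
$b$ is $\beta(z)$.
\end{proof}

We normalize $\kappa$ so that the sign in Lemma~\ref{L:compatible} is $+1$.

\begin{defn} \label{D:R}
Put
\[
N_\ell = \QQ \otimes \varprojlim_n N(\ell^n) \subseteq H^3(S, \Ql(2)),
\]
and let $N_\ell^\perp \subseteq H^3(S, \Ql(1))$ be its annihilator. By
Lemma~\ref{L:compatible}, $\Lambda_\ell$ annihilates each $N(\ell^n)$, so
$\Lambda_\ell \otimes \QQ \subseteq N_\ell^\perp$.

The group $H^2(K, H^1(\Sbar, \Ql(1)))$ is dual to the $G_K$-invariants in the
rational Tate module of $\Alb(S)$, which vanish. The Hochschild--Serre spectral
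sequence thus gives an exact sequence
\begin{equation} \label{eq:HS}
0 \to H^1(K, V_\ell) \to H^3(S, \Ql(1)) \to H^3(\Sbar, \Ql(1))^{G_K}.
\end{equation}
Put $R_\ell = R_\ell(S) = N_\ell^\perp \cap H^1(K, V_\ell)$. By duality, elements of
$N_\ell^\perp$ restrict to zero on every curve in $S$. Consequently,
$R_\ell \subseteq H^1(K, V_\ell^{\tr})$.
\end{defn}

\section{Locally trivial classes}

Our goal is to compare $\Lambda_\ell \otimes \QQ$ with $N_\ell^\perp$. We begin
with a lower bound for the former.

\begin{defn} \label{D:BK}
For $E$ a $p$-adic de Rham representation of $G_K$, Bloch and Kato
\cite[\S 3]{bloch-kato} construct an exact sequence
\begin{equation} \label{eq:BK}
0 \to E^{G_K} \to D_{\crys}(E)^{\phi=1} \to D_{\dR}(E)/\Fil^0
\xrightarrow{\exp} H^1(K, E).
\end{equation}
The image of $\exp$ is denoted $H^1_e(K,E)$. The \emph{dual exponential}
\[
\exp^*: H^1(K, E^\vee(1)) \to \Fil^0 D_{\dR}(E^\vee(1))
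\]
is the transpose of $\exp$, for Tate duality on one side and the trace of the de
Rham pairing on the other. On $H^1(K, \Qp)$, its kernel consists of the
unramified characters. For $\ell \neq p$, we put $H^1_e(K, V_\ell) = 0$.
\end{defn}

\begin{lemma} \label{L:lower}
The space $\Lambda_\ell \otimes \QQ$ surjects onto $H^3(\Sbar, \Ql(1))^{G_K}$ and
contains $H^1_e(K, V_\ell)$. In particular, $H^1_e(K, V_\ell) \subseteq R_\ell$.
\end{lemma}
\begin{proof}
Let $L \in H^1(|S^{\an}|, \calO^\times)$ be the class of an ample line bundle.
For $u \in H^1(|S^{\an}|, \ZZ)$, the product $u \cup L$ lies in $\Br^{\loc}(S)$, and
$\kappa(u \cup L) = \pm u \cup c_1(L)$. By Berkovich \cite{berkovich-tate},
$H^1(|S^{\an}|, \Ql) \cong H^1(\Sbar, \Ql)^{G_K}$ for every $\ell$. The first claim
thus follows from the hard Lefschetz theorem.

For the second claim, we may take $\ell = p$. We adapt the computation of
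\cite[Example~3.10.1]{bloch-kato} to cohomological degree two. Let $\calO'$ be
the sheaf on $|S^{\an}|$ of functions of absolute value everywhere less than
$|p|^2$. By compactness and GAGA,
$H^2(|S^{\an}|, \calO') \otimes \QQ = H^2(S, \calO)$. The exponential series carries
$\xi \in H^2(|S^{\an}|, \calO')$ to a class $\beta_\xi \in \Br^{\loc}(S)$.

On the pro-\'etale site of $S$, put
$\UU = \varprojlim_{x \mapsto x^p} (1 + \widehat{\calO}^{\circ\circ})$. The
logarithm gives an exact sequence
\[
0 \to \Qp(1) \to \UU \to \widehat{\calO} \to 0,
\]
whose connecting map carries $\xi$ to $\pm\kappa(\beta_\xi)$. By Scholze's
comparison theorem \cite{scholze}, we have
$H^i(S_{\CC_p}, \widehat{\calO}) = H^i(\Sbar, \Qp) \otimes \CC_p$ for all $i$. Since
$\UU(\CC_p)$ surjects onto $\CC_p$, the connecting maps over $\CC_p$ vanish. The
resulting short exact sequence in degree $2$ is the tensor product of
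$H^2(\Sbar, \Qp)$ with
\begin{equation} \label{eq:fundamental}
0 \to \Qp(1) \to \UU(\CC_p) = (B_{\crys}^+)^{\phi=p} \to \CC_p \to 0.
\end{equation}
Hence $\kappa(\beta_\xi)$ lies in $H^1(K, V_p)$, and is up to sign the Galois
coboundary of
\[
\xi \in H^2(S, \calO) = (H^2(\Sbar, \Qp) \otimes \CC_p)^{G_K} = D_{\dR}(V_p)/\Fil^0.
\]
After twisting by $\Qp(-1)$, \eqref{eq:fundamental} is the step $\Fil^{-1}$ of the
fundamental exact sequence which defines $\exp$. So
$\kappa(\beta_\xi) = \pm \exp(\xi)$, and these classes span $H^1_e(K, V_p)$.
\end{proof}

\section{Functions which are integrals along curves}

The following lemma is in the spirit of the converse to Abel's theorem
\cite{griffiths}. We will apply it three times.

\begin{defn} \label{D:tiny}
Let $H$ be the cube of a very ample line bundle on $S$. Let $C_0 \in |H|(K)$ be
smooth, and let $P_0 \in C_0(K)$. Choose local coordinates $x,y$ at $P_0$ with
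$C_0$ tangent to the $x$-axis, and a small open bidisc $\Delta$ around $P_0$. For
$C \in |H|$ close to $C_0$, the intersection $C \cap \Delta$ is the graph of an
analytic function of $x$ on an open disc, depending analytically on $C$.
Analytic $1$-forms on an open disc have primitives, so the integral $\int_Q^P$ of
such a form makes sense for $P,Q \in (C \cap \Delta)(K)$.
\end{defn}

\begin{lemma} \label{L:glue}
Let $\eta_0$ be an analytic $1$-form on $\Delta$. Let $\lambda_C$ be a rational
$1$-form on $C$, depending algebraically on $C$ in a Zariski neighborhood of
$C_0$, and regular on $C \cap \Delta$ for $C$ close to $C_0$. Let $\Omega$ and $\calU$
be small neighborhoods of $P_0$ in $S(K)$ and of $C_0$ in $|H|(K)$.

Suppose given a function $\psi: \Omega \to \Qp$ and forms
$\theta_C \in H^0(C, \Omega^1)$ for $C \in \calU$, with no continuity assumed, such
that
\begin{equation} \label{eq:along curves}
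\psi(P) - \psi(Q) = \Tr \int_Q^P (\theta_C + \lambda_C - \eta_0)
\qquad (C \in \calU;\ P,Q \in C \cap \Omega).
\end{equation}
\begin{enumerate}
\item[(a)]
There is a rational $1$-form $\eta$ on $\Sbar$, regular at $P_0$, such that
$d\eta = d\eta_0$ near $P_0$, and $\eta|_C = \theta_C + \lambda_C$ for all
$C \in \calU$ through $P_0$.
\item[(b)]
If all $\lambda_C$ vanish, then $\eta$ is regular on $\Sbar$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first show that $\psi$ is $\Qp$-analytic near $P_0$. If
$\theta \in H^0(C_0, \Omega^1)$ is nonzero, then $\Tr \int_{P_0}^P \theta$ does not
vanish identically near $P_0$, because a nonconstant analytic map from a disc to
$K$ has image with nonempty interior. We may thus choose
$P_1, \dots, P_r \in C_0 \cap \Omega$ such that the functionals
$\Tr \int_{P_0}^{P_j}$ form a basis of the $\Qp$-dual of $H^0(C_0, \Omega^1)$. For
$j=0,\dots,r$, choose $D_j \in \calU$ meeting $C_0$ transversally at $P_j$. For $C$
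close to $C_0$, there is a point $P_j(C) \in C \cap D_j$ near $P_j$ depending
analytically on $C$.

By \eqref{eq:along curves} for $D_j$, the function $\psi(P_j(C))$ is $\Qp$-analytic
in $C$. The equations \eqref{eq:along curves} for $C$ and the pairs
$P_j(C), P_0(C)$ form an invertible linear system for $\theta_C$, with
$\Qp$-analytic coefficients. Hence $\theta_C$ is $\Qp$-analytic in $C$ near $C_0$. Now
take a pencil containing $C_0$ which does not have $P_0$ as a base point, and let
$C(P)$ be its member through $P$. Applying \eqref{eq:along curves} to $C(P)$ and the
points $P, P_0(C(P))$ shows that $\psi$ is $\Qp$-analytic near $P_0$.

A $\Qp$-analytic function $f$ near the origin of $K^s$ has a Taylor series over
$\Kbar$ in the variables $\sigma(x_i)$, for $\sigma$ running over the
$\Qp$-embeddings of $K$ into $\Kbar$. Define
$f^{\mathrm{hol}} \in \Kbar[[x_1,\dots,x_s]]$ by setting $\sigma(x_i) = 0$ for all
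$\sigma$ other than the inclusion. This operation commutes with pullback along
$K$-analytic maps preserving the origin. For $F$ a $K$-analytic function, it
carries $\Tr F$ to $F$ plus a constant. The formal $1$-form
$\eta = d\psi^{\mathrm{hol}} + \eta_0$ therefore satisfies both identities in (a).

To see that $\eta$ is rational, choose $C_1 \in |H|(K)$ meeting $C_0$ transversally
at $P_0$. Trivialize $H$ near $P_0$, and change coordinates so that $y$ and $x$ are
the equations of $C_0$ and $C_1$. The pencil they span has members $y = tx$.
Writing $\eta = a\,dx + b\,dy$, the restriction of $\eta$ to such a member is
$g\,dx$ with
\[
g = a(x,tx) + t\,b(x,tx) \in \Kbar[t][[x]].
\]
Choose $g_1, \dots, g_s \in K(S)$ such that the $g_i\,dx$ form a $K(t)$-basis for the
span of $\lambda_C$ and the regular forms on the generic member $C$ of the pencil.
For infinitely many $t \in K$, the specializations of the series
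$g, g_1, \dots, g_s$ are linearly dependent. The maximal minors of their matrix of
coefficients are rational functions of $t$, so they vanish identically. Hence
$g \in \sum_i \Kbar(t) g_i \subseteq \Kbar(S)$.

The substitution $y = tx$ embeds $\Kbar[[x,y]]$ into $\Kbar(t)[[x]]$, so we
conclude that $xa + yb$ is a rational function. This function is the value of
$\eta$ on a rational vector field tangent to the pencil. The sections of $H$
vanishing at $P_0$ define a birational map, so two general choices of $C_1$ give
generically independent vector fields. This proves (a).

For (b), suppose that $\eta$ has a pole along a curve $D$. A general member $C$ of
$|H|$ through $P_0$ meets $D$ at a general point and in a general direction, so
$\eta|_C$ has a pole. This is a contradiction, because the members of $\calU$
through $P_0$ are Zariski dense among all members through $P_0$.
\end{proof}

\begin{remark} \label{R:log}
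Let $J_C$ be the Jacobian of $C$. A homomorphism from an open subgroup of $J_C(K)$
to $\Zl$ is zero if $\ell \neq p$. If $\ell = p$, it is automatically continuous, and
so equals $\Tr \langle \theta_C, \log(\cdot) \rangle$ for a unique
$\theta_C \in H^0(C, \Omega^1)$. The logarithm of the relative Jacobian is analytic
near the zero section. Hence for $C$ near $C_0$ and $P,Q \in C(K)$ near $P_0$, the
value of this homomorphism on $P-Q$ is $\Tr \int_Q^P \theta_C$.
\end{remark}

\begin{lemma} \label{L:torsion-free}
A character of $\CH_0(S)$ of $\ell$-power order which vanishes on the torsion
subgroup is given by an algebraic Brauer class.
\end{lemma}
\begin{proof}
We have $\mathrm{Ext}^1(A, \Zl) = 0$ for any torsion-free abelian group $A$. The
character is therefore the reduction modulo $\Zl$ of $\ell^{-m} \psi$, for some $m$
and some homomorphism $\psi: \CH_0(S) \to \Zl$. It suffices to show that $\psi$ is
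given by a class in $H^2(S, \Ql(1))$, that is, by a linear functional on
$H^4(S, \Ql(2))$.

By Bertini's theorem \cite{altman-kleiman}, any zero-cycle $z$ of degree $0$ is
supported on a smooth curve $C_0$ in a linear system $|H|$ as in
Definition~\ref{D:tiny}. If $\ell \neq p$, then $\psi(z) = 0$ by
Remark~\ref{R:log}, and $\psi$ is a multiple of the degree.

Suppose that $\ell = p$ and that $z$ maps to zero in $\Alb(S)$. We claim that
$\psi(z) = 0$. Replacing $K$ by a finite extension and $\psi$ by its composition with
the pushforward, we may assume that $C_0$ has a rational point $P_0$. By
Remark~\ref{R:log}, we may apply Lemma~\ref{L:glue} with $\eta_0 = 0$ and
$\lambda_C = 0$. It shows that $\theta_{C_0}$ is the restriction of a regular form on
$\Sbar$, and hence is pulled back from $\Alb(S)$. This proves the claim.

On cycles of degree $0$, $\psi$ thus factors through an open subgroup of
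$\Alb(S)(K)$, and so through a $\Qp$-linear functional on the Lie algebra. The
Kummer map embeds this Lie algebra into $H^1(K, H^3(\Sbar, \Qp(2)))$. The degree
and the Kummer map are the first two graded pieces of the cycle class map to
$H^4(S, \Qp(2))$, so $\psi$ extends to the desired functional.
\end{proof}

\section{Semistable surfaces}

\begin{defn} \label{D:defect}
Let $\calS$ be a projective strictly semistable model of $S$ over $\gotho_K$, with
special fibre $Y$. After an unramified extension of $K$, the components $Y_i$ of
$Y$ and the components of their intersections are geometrically connected, and
the geometric N\'eron--Severi groups of the $Y_i$ are defined over the residue
field. We assume this in the present section and the next.

Let $\tau_i$ be the number of Frobenius eigenvalues on
$H^2(\overline{Y}_i, \Ql(1))$ which are roots of unity, counted with multiplicity.
It is independent of $\ell \neq p$, and may also be computed in crystalline
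cohomology \cite{katz-messing}. The \emph{Tate defect} of $\calS$ is
\[
\delta(\calS) = \sum_i \left( \tau_i - \operatorname{rank} \NS(Y_i) \right).
\]
It vanishes if and only if each $Y_i$ satisfies Tate's conjecture for divisors
over every finite extension of the residue field \cite{tate}.
\end{defn}

\begin{defn} \label{D:boundary}
Let $\calN \subseteq \bigoplus_i \NS(Y_i) \otimes \QQ$ consist of the tuples whose
degrees agree on each double curve. Each element of $\calN$ defines a functional
on $\CH_1(Y)$, and the resulting map $\CH_1(Y) \otimes \QQ \to \calN^\vee$ is
surjective. Let $M \subseteq \calN^\vee$ be the annihilator of the classes of the
line bundles $\calO(Y_i)$.

Write $\CH_1(\calS)$ for the Chow group of cycles of codimension two on $\calS$.
The complex \eqref{eq:gersten} is a quotient of the analogous complex for $\calS$,
which gives an exact sequence
\begin{equation} \label{eq:localization}
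N(n) \xrightarrow{\partial} \CH_1(Y)/n \to \CH_1(\calS)/n.
\end{equation}
Here $\partial$ takes $(f_C)$ to the vertical part of the sum of the divisors of the
$f_C$ on the closures of the curves $C$. In the limit, we obtain a map
$\partial: N_\ell \to M \otimes \Ql$.
\end{defn}

For $\ell \neq p$, the next lemma also follows from \cite{saito-sato}. The moving
argument in its proof is modeled on that paper and on Bloch's appendix to
\cite{esnault-wittenberg}.

\begin{lemma} \label{L:boundary}
The map $\partial: N_\ell \to M \otimes \Ql$ is surjective.
\end{lemma}
\begin{proof}
Take $v \in \CH_1(Y)$ with $v \cdot Y_i = 0$ for all $i$. We first show that every
homomorphism $\psi: \CH_1(\calS) \to \Zl$ kills $v$. For this we may make finite
unramified extensions of $K$, and so use Bertini's theorem on the special fibre.

We may write $v$ as a combination of smooth curves $E \subset Y_i$ which are not
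double curves. Given $E$, let $\calD \subset \calS$ be a general hypersurface of
large degree containing it. Its special fibre is a generically reduced curve
containing no double curve. The conormal bundle of $E$ in $\calS$ has rank
$2 > \dim E$, so $\calD$ is regular along $E$, and $E$ is a Cartier divisor on
$\calD$. Write $\calO_{\calD}(E)$ as a quotient of two sufficiently ample bundles and
take general sections. We find that $E$ is rationally equivalent on $\calS$ to a
combination of sections of $\calS$ over $\gotho_K$, whose reductions are distinct
and avoid any given finite set. Thus $v$ is rationally equivalent to a combination
$z$ of sections with distinct reductions.

Call a divisor $\calC \subset \calS$ \emph{transverse} if it meets all strata of $Y$
transversally and each $\calC \cap Y_i$ is geometrically connected. It is then a
regular semistable curve over $\gotho_K$. By Bertini's theorem, there is a
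transverse divisor $\calC_0$ containing the support of $z$ and at least one
section $P_0$, whose generic fibre $C_0$ lies in a system $|H|$ as in
Definition~\ref{D:tiny}. Since $z \cdot Y_i = 0$ for all $i$, the class of $z$ lies
in the group $\Pic^0(\calC_0)$ of line bundles of degree $0$ on every component.
This is an open subgroup of $J_{C_0}(K)$, so $\psi(z) = 0$ if $\ell \neq p$.

Suppose that $\ell = p$. For $C$ close to $C_0$, the closure $\calC$ of $C$ has the
same special fibre as $\calC_0$, and so is transverse. For $P,Q \in C(K)$ near $P_0$,
the difference of their closures lies in $\Pic^0(\calC)$. By Remark~\ref{R:log}
and Lemma~\ref{L:glue}, the restriction of $\psi$ to $\Pic^0(\calC_0)$ factors
through $\Alb(S)(K)$. The generic fibre of $z$ is rationally trivial on $S$, so
again $\psi(z) = 0$.

It follows that $v$ is divisible by all powers of $\ell$ in $\CH_1(\calS)$ modulo
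torsion. The group $\CH_1(Y)$ is finitely generated and $\CH_0(S)[\ell]$ is finite, so
$\CH_1(\calS)[\ell]$ is finite. The $\ell$-primary torsion of $\CH_1(\calS)$ is
therefore the sum of a divisible group and a finite group, say of order $m$. Then
$mv \in \ell^n \CH_1(\calS)$ for all $n$. By \eqref{eq:localization} and the
finiteness of the $N(\ell^n)$, the class of $mv$ lies in $\partial(N_\ell)$. These
classes span $M$.
\end{proof}

\begin{lemma} \label{L:count}
For $\ell \neq p$, we have $\dim H^1(K, V_\ell) \leq \dim M + \delta(\calS)$. For
$\ell = p$, we have
\[
\dim \ker\left(\exp^*|_{H^1(K,V_p)}\right) - \dim H^1_e(K, V_p)
\leq \dim M + \delta(\calS).
\]
\end{lemma}
\begin{proof}
For $E$ an $\ell$-adic representation, put $t(E) = \dim E^{G_K}$ if $\ell \neq p$,
and $t(E) = \dim_{\Qp} D_{\crys}(E)^{\phi=1}$ if $\ell = p$. We use the weight
spectral sequence of \cite{rapoport-zink} for $\ell \neq p$. For $\ell = p$, we use
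that of \cite{mokrane} together with the semistable comparison theorem
\cite{tsuji}.

The square of the monodromy operator maps the weight $4$ part of $H^2$
isomorphically onto the weight $0$ part. Indeed, it is the natural map from
$2$-cycles of the dual complex to $2$-cochains modulo coboundaries. Hence
$t(V_\ell(1)) = 0$. On the weight $2$ part, the kernel of monodromy is a quotient of
\[
\ker \Big( \bigoplus_i H^2(\overline{Y}_i) \to
\bigoplus_{i<j} H^2(\overline{Y}_i \cap \overline{Y}_j) \Big)
\]
in which the classes of the $\calO(Y_i)$ vanish. After one Tate twist, the
generalized eigenspace of Frobenius for the eigenvalue $1$ on the displayed space
has dimension at most $\dim \calN + \delta(\calS)$. Hence
$t(V_\ell) \leq \dim M + \delta(\calS)$.

For $\ell \neq p$, duality and the Euler characteristic formula give
$\dim H^1(K, V_\ell) = t(V_\ell)$. For $\ell = p$, put $d = [K:\Qp]$,
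$b_2 = \dim V_p$ and $h^0 = \dim V_p^{G_K}$. The same results and \eqref{eq:BK} give
\begin{align*}
\dim H^1(K, V_p) &= d b_2 + h^0, \\
\dim H^1_e(K, V_p(1)) &= d(b_2 - p_g), \\
\dim H^1_e(K, V_p) &= d p_g + h^0 - t(V_p).
\end{align*}
The kernel of $\exp^*$ is the annihilator of $H^1_e(K, V_p(1))$, so it has dimension
$d p_g + h^0$. The difference in the statement is thus $t(V_p)$.
\end{proof}

\section{Small rectangles and the dual exponential}

In this section $\ell = p$. We need the cohomology of $S$ relative to a
configuration of curves, in a form which does not degenerate when the
configuration shrinks to a point.

\begin{defn}
A \emph{grid} $W$ consists of two finite families $(C_a)$, $(C'_b)$ of smooth
geometrically connected curves in $S$, together with \emph{nodes}
$P_{ab} \in (C_a \cap C'_b)(K)$. Repetitions among the curves and among the nodes
are allowed. In \'etale or de Rham cohomology, let $R\Gamma(S,W)$ be the total
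complex of
\[
R\Gamma(S) \to \bigoplus_a R\Gamma(C_a) \oplus \bigoplus_b R\Gamma(C'_b)
\to \bigoplus_{a,b} R\Gamma(P_{ab}),
\]
in which the second arrow is the difference of the two restrictions. Define
$R\Gamma(W)$ in the same way from the last two terms. In de Rham cohomology,
$\Fil^1$ is induced by the subcomplexes $\Omega^{\geq 1}$; note that the nodes do not
contribute to these. Put
\[
E_W = H^2(\Sbar, \overline{W}; \Qp)^\vee.
\]
\end{defn}

\begin{theorem} \label{T:transport}
The representation $E_W$ is de Rham, and there is a filtered isomorphism
$D_{\dR}(E_W) \cong H^2_{\dR}(S,W)^\vee$, functorial in $W$. Let $W_t$ be a family of
grids over a smooth rigid space $T$, and let $t_0 \in T(K)$. Then for $t \in T(K)$
close to $t_0$, Gauss--Manin parallel transport carries
$D_{\crys}(E_{W_{t_0}})^{\phi=1}$ into $D_{\crys}(E_{W_t})^{\phi=1}$.
\end{theorem}
\begin{proof}
For a smooth proper family, the \'etale cohomology is a de Rham local system
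associated to the filtered Gauss--Manin connection \cite[Theorem~8.8]{scholze}.
The comparison is induced by natural maps of complexes of sheaves, so it passes
to the total complex of a finite diagram of smooth proper families. In
particular, the $E_{W_t}$ form a de Rham local system on $T$, which admits a
$\Zp$-lattice.

By Shimizu's monodromy theorem \cite{shimizu}, such a local system becomes
horizontal semistable on a neighborhood of $t_0$ after a finite extension of $K$.
Consequently, for $t$ close to $t_0$, parallel transport is induced by an
isomorphism between the $(\phi, N, G_K)$-modules of the two fibres; see also
\cite[\S 3]{betts-stix}. This implies the claim.
\end{proof}

\begin{defn} \label{D:rectangle}
Retain notation as in Definition~\ref{D:defect}. Let $\calH$ be the cube of a
sufficiently ample line bundle on $\calS$, with generic fibre $H$. After an
unramified extension, we may choose transverse divisors in $|\calH|$ whose generic
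fibres $C_0, C'_0$ meet transversally at a point $P_0 \in S(K)$. Choose a small bidisc
$\Delta$ around $P_0$ as in Definition~\ref{D:tiny}, with axes tangent to $C_0$ and
$C'_0$, lying in a single residue class of $\calS$. Let $\calU, \calU'$ be small
disjoint neighborhoods of $C_0, C'_0$ in $|H|(K)$. Their members have transverse
closures, and any $C \in \calU$ and $C' \in \calU'$ meet in exactly one point of
$\Delta$. We use these points as nodes.

The \emph{rectangle} $W(C,C')$ is the grid formed by $(C_0,C)$ and $(C'_0,C')$.
Restrict its relative de Rham complex to $\Delta$. By the Poincar\'e lemma on
$\Delta$ and on the four discs, the result is quasi-isomorphic to the augmented
cochain complex $K \to K^4 \to K^4$ of a square. Its cohomology in degree $2$ is $K$,
so we obtain a functional
\[
\Gamma_{C,C'}: H^2_{\dR}(S, W(C,C')) \to K.
\]
Explicitly, suppose that a class in $\Fil^1$ is given on $\Delta$ by a $2$-form
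$d\eta_0$, together with a $1$-form $\mu_D$ on each of the four curves $D$. Its
image under $\Gamma_{C,C'}$ is then $\pm \oint (\mu - \eta_0)$. Here $\oint$ denotes
the sum of the integrals between consecutive nodes along the four sides.
\end{defn}

\begin{lemma} \label{L:rectangle}
After shrinking $\calU$ and $\calU'$, we have
$\Gamma_{C,C'} \in D_{\crys}(E_{W(C,C')})^{\phi=1}$ for all $C \in \calU$ and
$C' \in \calU'$.
\end{lemma}
\begin{proof}
Restriction to $\Delta$ makes sense in the family of rectangles and commutes with
the Gauss--Manin connections, so $\Gamma_{C,C'}$ is horizontal. For
$(C,C') = (C_0,C'_0)$, all four nodes equal $P_0$, and $\Gamma_{C_0,C'_0}$ is obtained
by restricting every term of the diagram to $P_0$. This restriction is algebraic,
so $\Gamma_{C_0,C'_0}$ comes from a $G_K$-invariant element of $E_{W(C_0,C'_0)}$. Now
apply Theorem~\ref{T:transport}.
\end{proof}

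\begin{defn}
Let $h \in M$ be the class of the special fibre of a transverse divisor in
$|\calH|$. It is nonzero because $\calH$ has positive degree on it. Let $R'_p$ be the
subspace of $H^1(K, V_p)$ annihilating $\partial^{-1}(\Qp h) \subseteq N_p$. It contains
$R_p$.
\end{defn}

\begin{theorem} \label{T:dual exp}
The space $R'_p$ is a proper subspace of the kernel of
$\exp^*: H^1(K, V_p) \to \Fil^1 H^2_{\dR}(S)$.
\end{theorem}
\begin{proof}
Take $c \in R'_p$ and put $e = \exp^*(c)$.

We first note that $e$ is orthogonal to every curve in $\Sbar$. Let $D \subset S$ be
an integral curve, whose normalization has constant field $K_D$. Units of
$\gotho_{K_D}$, viewed as functions on $D$, define elements of $\ker(\partial)$. Hence
the class in $H^1(K_D, \Qp)$ obtained by restricting $c$ to $D$ is orthogonal to all
units. It is thus unramified, so its dual exponential vanishes. That dual
exponential is the degree of $e$ on a geometric component of $D$.

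Let $W$ be the grid formed by finite subsets of $\calU$ and $\calU'$ containing $C_0$
and $C'_0$. We next check that $c$ vanishes in $H^3(W, \Qp(1))$. For $n$ a power of
$p$, an element of the dual of $H^3(W, \mu_n)$ maps to a class $(f_C) \in N(n)$
supported on the curves of $W$. Let $C^\circ$ be the complement of the nodes in $C$.
Dualizing $H^3_c(C^\circ, \mu_n) \to H^3(W, \mu_n)$, we see that $f_C$ comes from
$H^1(C^\circ, \mu_n)$. That is, $\divi(f_C)$ is supported on the nodes modulo $n$.

All nodes on $C$ specialize to one smooth point of the special fibre of the
closure $\calC$, and $\divi(f_C)$ has degree $0$. Hence the vertical part $v_C$ of the
divisor of $f_C$ on $\calC$ has intersection number divisible by $n$ with every
vertical component. The kernel of the intersection matrix of $\calC$ is generated
by the whole fibre. So for some $m \neq 0$ independent of $n$, the cycle $m v_C$ is
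congruent modulo $n$ to a multiple of the fibre. Passing to the limit, we find that
the dual of $H^3(W, \Qp(1))$ maps into $\partial^{-1}(\Qp h)$. This proves that
$c|_W = 0$.

We may thus lift $c$ to $\tilde{c} \in H^3(S, W; \Qp(1))$. The image of $\tilde{c}$ over
$\Kbar$ comes from $H^2(\overline{W}, \Qp(1))$. This group is spanned by classes of
closed points of the curves $C^\circ$, which are defined over $K$. After modifying
$\tilde{c}$ by these, we may assume that it vanishes over $\Kbar$. It then defines a
class in $H^1(K, E_W^\vee(1))$ lifting $c$, whose dual exponential
$\tilde{e} \in \Fil^1 H^2_{\dR}(S,W)$ lifts $e$. By Lemma~\ref{L:rectangle} and
\eqref{eq:BK}, the map $\exp$ kills $\Gamma_{C,C'}$ for each rectangle in $W$. Since
$\exp^*$ is the transpose of $\exp$, we conclude that
\begin{equation} \label{eq:period}
\Tr \Gamma_{C,C'}(\tilde{e}) = 0.
\end{equation}

To make this explicit, fix an affine open cover $(U_i)$ of $S$ with $\Delta$ contained
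in the analytification of $U_0$, as we may for $\Delta$ small. Represent $e$ by a
cocycle $(\omega_i, \eta_{ij})$ of $\Omega^{\geq 1}$, so that
$\omega_j - \omega_i = d\eta_{ij}$. Since $e \cdot H = 0$, there are $1$-forms
$\lambda_{C,i}$ on $C \cap U_i$ with $\lambda_{C,j} - \lambda_{C,i} = \eta_{ij}|_C$. We
choose these to depend algebraically on $C$, over an affine open subset of $|H|$
which contains $\calU \cup \calU'$ and parametrizes smooth curves. Put
$\lambda_C = \lambda_{C,0}$, and write $\omega_0 = d\eta_0$ on $\Delta$.

Because $H^2(S, \Omega^{\geq 1})$ injects into $H^2_{\dR}(S)$, we can represent $\tilde{e}$
by a cocycle of $\Omega^{\geq 1}$ whose component on $S$ is $(\omega_i, \eta_{ij})$. Its
component on a curve $C$ of $W$ then has the form $(\lambda_{C,i} + \theta_C)_i$ with
$\theta_C \in H^0(C, \Omega^1)$. Equation \eqref{eq:period} now reads
\begin{equation} \label{eq:closed}
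\Tr \oint_{W(C,C')} (\theta + \lambda - \eta_0) = 0.
\end{equation}
Regard \eqref{eq:closed}, for all $(C,C') \in \calU \times \calU'$, as a system of
inhomogeneous $\Qp$-linear equations in the $\theta_D$, for $D \in \calU \cup \calU'$.
Each equation involves finitely many unknowns, and we have solved every finite
subsystem. Hence the whole system has a solution; fix one.

Each $P \in S(K)$ close to $P_0$ is the node of some pair $(C,C')$. Define $\psi(P)$ as
the trace of the integral of $\theta + \lambda - \eta_0$ from $P_0$ to $P$, first along
$C'_0$ and then along $C$. By \eqref{eq:closed}, we get the same value by integrating
along $C_0$ and then along $C'$. The first expression does not involve $C'$ and the
second does not involve $C$, so $\psi(P)$ depends only on $P$. By construction, $\psi$
satisfies \eqref{eq:along curves}. By Lemma~\ref{L:glue}, $\omega_0$ is the
differential of a rational $1$-form. Hence $e$ vanishes on a dense open subset of
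$\Sbar$, and so lies in $\NS(\Sbar) \otimes \Kbar$. As $e$ is orthogonal to all curves,
it is zero.

Finally, let $\chi \in H^1(K, \Qp)$ be a nonzero unramified character. Then
$\chi \cup c_1(H)$ is killed by $\exp^*$. It does not lie in $R'_p$, because its
restriction to $C_0$ is nonzero.
\end{proof}

\section{The duality theorem}

We now return to an arbitrary surface $S$.

\begin{defn}
A \emph{semistable cover} of $S$ consists of a finite extension $K'$ of $K$, a
projective strictly semistable scheme $\calS'$ over $\gotho_{K'}$ whose generic fibre
$S'$ is a geometrically connected surface, and a dominant rational map
$S' \dashrightarrow S \times_K K'$. Such covers exist by de Jong's theorem
\cite{dejong}. Let $\delta(S)$ be $0$ if $p_g(S) = 0$, and otherwise the minimum of
$\delta(\calS')$ over all semistable covers.
\end{defn}

\begin{theorem} \label{T:rational}
For every prime $\ell$, the codimension of $\Lambda_\ell \otimes \QQ$ in
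$N_\ell^\perp$ is at most $\delta(S)$.
\end{theorem}
\begin{proof}
By Lemma~\ref{L:lower} and \eqref{eq:HS}, it suffices to prove that
\begin{equation} \label{eq:bound}
\dim R_\ell(S)/H^1_e(K, V_\ell) \leq \delta(S).
\end{equation}
If $p_g(S) = 0$, then $R_\ell \subseteq H^1(K, V_\ell^{\tr}) = 0$.

Suppose next that $S$ has a model $\calS$ as in Definitions~\ref{D:defect}and~\ref{D:rectangle}. By Lemma~\ref{L:lower}, the annihilator of any subspace of
$N_\ell$ surjects onto the last term of \eqref{eq:HS}. So for a subspace of
codimension $r$ in $N_\ell$, its annihilator in $H^1(K, V_\ell)$ has dimension
$\dim R_\ell + r$. For $\ell \neq p$, apply this to $\ker(\partial)$. By
Lemma~\ref{L:boundary}, we get
\[
\dim R_\ell + \dim M \leq \dim H^1(K, V_\ell).
\]
For $\ell = p$, apply it to $\partial^{-1}(\Qp h)$. By Lemma~\ref{L:boundary} and
Theorem~\ref{T:dual exp}, we get
\[
\dim R_p + \dim M - 1 = \dim R'_p \leq \dim \ker(\exp^*) - 1.
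\]
In both cases, Lemma~\ref{L:count} bounds the left side of \eqref{eq:bound} by
$\delta(\calS)$.

In general, take a semistable cover. After an unramified extension of $K'$, the
previous paragraph applies to $S'$. Resolve the rational map by morphisms
$g: \tilde{S} \to S'$ and $f: \tilde{S} \to S$, with $\tilde{S}$ smooth projective and $g$
birational. Pullback and pushforward along $f$ and $g$ preserve the classes
vanishing at the generic point. By duality, $g_* f^*$ maps $R_\ell(S)$ into
$R_\ell(S')$. On transcendental parts, $g_* f^*$ is a split injection of
$G_{K'}$-representations. Moreover, a class lies in $H^1_e$ if and only if its
restriction to $K'$ does. Hence the left side of \eqref{eq:bound} for $S$ is at most
that for $S'$.
\end{proof}

\begin{theorem} \label{T:main}
Let $S$ be a smooth projective geometrically connected surface over a finite
extension of $\Qp$.
\begin{enumerate}
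\item[(a)]
For every prime $\ell$, including $p$, the characters of $\CH_0(S)$ of $\ell$-power
order, modulo the analytic ones, form a finite group generated by at most
$\delta(S)$ elements.
\item[(b)]
If $\delta(S) = 0$, then every character of finite order of $\CH_0(S)$ is analytic.
In that case, the left kernel of the pairing
\[
\CH_0(S) \times H^2_{\mathrm{et}}(S^{\an}, \Gm) \to \QQ/\ZZ
\]
is the maximal divisible subgroup of $\CH_0(S)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\Phi$ be the group of characters of $\ell$-power order, and let $\Phi^{\an}$ be
the subgroup of analytic ones. Say that $c \in H^3(S, \Zl(1))$ \emph{represents}
$\varphi \in \Phi$ if
\[
\langle c, \alpha \rangle = \varphi(z(\alpha))
\qquad (n \geq 1,\ \alpha \in N(\ell^n)).
\]
By Theorem~\ref{T:MS}, $\varinjlim N(\ell^n)$ is a subgroup of
$H^3(S, \Ql/\Zl(2))$, whose Pontryagin dual is $H^3(S, \Zl(1))$. Hence every
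$\varphi$ is represented by some $c$.

Let $\tilde{\Phi}$ be the $\Zl$-module of classes which represent some element of
$\Phi$. As characters in $\Phi$ have finite order, the image of $\tilde{\Phi}$ in
$H^3(S, \Ql(1))$ lies in $N_\ell^\perp$. Two characters represented by the same class
agree on the torsion subgroup of $\CH_0(S)$, so by Lemma~\ref{L:torsion-free} they
differ by an algebraic Brauer class. We thus obtain a surjection
$\tilde{\Phi} \to \Phi/\Phi^{\an}$.

Suppose that $c$ represents $\varphi$, and that $\ell^m c \in \Lambda_\ell$ for some $m$.
We claim that $\varphi$ is analytic. Since $\kappa(\Br^{\loc}(S))$ is dense in
$\Lambda_\ell$, we can write
\[
\ell^m (c + c') = \kappa(\beta_0)
\qquad (c' \in \Lambda_\ell,\ \beta_0 \in \Br^{\loc}(S)).
\]
The class $c + c'$ also represents $\varphi$, so we may assume that $c' = 0$. Then
$\kappa_{\ell^m}(\beta_0) = 0$, so $\beta_0 = \ell^m \beta$ for some
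$\beta \in \Br^{\an}(S)$. The difference $c - \kappa(\beta)$ is killed by $\ell^m$. As
noted in Definition~\ref{D:pairing}, we may therefore modify $\beta$ by an algebraic
class killed by $\ell^m$ so that $c = \kappa(\beta)$. The character defined by $\beta$
is killed by $\ell^m$, and is represented by $c$ by Lemma~\ref{L:compatible}. This
proves the claim.

By the claim and Theorem~\ref{T:rational}, $\Phi/\Phi^{\an}$ is a quotient of a free
$\Zl$-module of rank at most $\delta(S)$. It is also torsion, which proves (a).

If $\delta(S) = 0$, then by (a) the analytic characters are exactly the characters of
finite order. The left kernel is therefore $A = \bigcap_n n \CH_0(S)$, which contains
every divisible subgroup. Take $a \in A$ and $m \geq 1$. By Theorem~\ref{T:MS}, the
solutions of $ma' = a$ form a finite set. This set meets $n\CH_0(S)$ for every $n$, so
it meets $A$. Hence $A$ is divisible, proving (b).
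\end{proof}

\begin{example}
We have $\delta(S) = 0$, so that Theorem~\ref{T:main}(b) holds unconditionally, in
each of the following cases.
\begin{enumerate}
\item[(a)]
We have $p_g(S) = 0$. This includes all conic bundles over curves, Enriques
surfaces and bielliptic surfaces.
\item[(b)]
The surface $\Sbar$ is rationally dominated by a product of two curves. This
includes abelian, Kummer and Fermat surfaces. Indeed, over a finite extension, a
product of curves has a strictly semistable model obtained by blowing up a product
of semistable curves \cite{gross-schoen}. The components of its special fibre are
birational to products of curves, and so satisfy Tate's conjecture \cite{tate}.
\item[(c)]
The prime $p$ is odd, and $S$ is a K3 surface having a smooth projective model
over a finite extension. Here Tate's conjecture holds by \cite{madapusi}.
\end{enumerate}
In (a) and (b), the reduction of $S$ over $K$ may be arbitrarily wild.
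\end{example}

\section{Further remarks}

\begin{remark}
The proof of Theorem~\ref{T:main} also measures the failure of the algebraic Brauer
group. If $\varphi$ is represented by a torsion class, then $\varphi$ is algebraic.
Hence the characters of $\ell$-power order, modulo the algebraic ones, are generated
by at most $\dim N_\ell^\perp$ elements.

For $p_g(S) = 0$, this dimension is that of $H^1(|S^{\an}|, \QQ)$. In this case, the
new characters come from roots of the classes $u \cup L$ of Lemma~\ref{L:lower}.
So any example of the kind found by Parimala and Suresh requires a loop in the
Berkovich space.
\end{remark}

\begin{remark}
Saito and Sato \cite{saito-sato-regulator} relate the finiteness of $p$-primary
torsion in codimension two to the surjectivity of a $p$-adic regulator. For
surfaces, our results show that some surjectivity is necessary.

By Lemma~\ref{L:lower} and duality, $N_p$ maps isomorphically onto the annihilator
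of $R_p$ in $H^1(K, V_p(1))$. By Theorem~\ref{T:dual exp}, applied on a semistable
cover, $\exp^*$ kills $R_p$. So for every surface $S$, the image of $N_p$ contains
$H^1_e(K, V_p(1))$. On the other hand, Bloch's exact sequence \cite{ctss}
\[
0 \to H^1(S, \mathcal{K}_2)/n \to N(n) \to \CH_0(S)[n] \to 0
\]
shows that the corank of the $p$-primary torsion of $\CH_0(S)$ is the codimension in
$N_p$ of the span of $H^1(S, \mathcal{K}_2)$. This torsion is therefore infinite
unless the span of the regulators contains $H^1_e(K, V_p(1))$.
\end{remark}

\begin{remark}
Tate's conjecture enters only through Lemma~\ref{L:count}. We do not know how to
prove the conclusion of Theorem~\ref{T:main}(b) for all surfaces without it. The
restriction to surfaces enters most seriously through Theorem~\ref{T:MS}, which is
special to cycles of codimension two. The pairing of Definition~\ref{D:pairing}
exists in every dimension, but we make no claim about its left kernel in dimension
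at least three.
\end{remark}

\end{document}
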